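\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Tt}{\mathbb T}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gap}{gap}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title[Dissipation without overturning or mixing]{Dissipation without overturning or mixing up to the Onsager exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

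\begin{document}

\begin{abstract}
We prove that, for every $\alpha<1/3$, the two-dimensional Euler equations of a homogeneous or stably stratified Boussinesq fluid have solutions of class $C^{0,\alpha}$ with prescribed energy whose material layers remain $C^{1,\beta}$ graphs, and whose particle flow is unique and almost Lipschitz, uniformly for all time. We also prove that a H\"older continuous solution with a $C^1$ particle flow conserves its energy.
\end{abstract}

\maketitle

\section{Introduction}

Much of the theory of surface and internal waves concerns flows which do not overturn. In such a flow the fluid is a stack of material layers, each of them a graph over the horizontal, and the height of the layers can be taken as an unknown, as in the method of Dubreil-Jacotin. For steady water waves, weak solutions of the height equation were constructed by Constantin and Strauss \cite{CS}. Varvaruca and Zarnescu \cite{VZ} showed that this equation is equivalent to the Euler system when the velocity is of class $C^{0,\alpha}$ with $\alpha>1/3$. The central step in their proof is Bernoulli's law, the steady form of energy conservation, which they obtain by the commutator method of \cite{CET}. This leads to a general question. Is $1/3$ a true threshold for the conservation of energy in a flow whose layers stay regular and ordered, or does a loss of energy require the layers to break?

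When no constraint is placed on the motion of the particles, the exponent $1/3$ is optimal, as Onsager conjectured. This was proved by the convex integration method of \cite{DS}: see \cite{I,BDSV} in three dimensions, \cite{GR,DLY} in two, and \cite{K,MNY} for the Boussinesq system with a H\"older continuous density. These results do not provide regular material layers. In fact, the usual picture of turbulence associates the loss of energy with an explosive separation of particles, non-unique trajectories, and anomalous dissipation of transported scalars; see \cite{BGK}, and \cite{D} for the question of how far dispersion and dissipation are really linked. Weak Euler flows which dissipate scalars anomalously are constructed in \cite{BSW}.

Our main result, Theorem 1 in Section 4, shows that none of these effects is necessary, at any exponent below $1/3$. For the time-dependent Euler equations on the two-dimensional torus, with or without a stable stratification, we construct solutions of class $C^{0,\alpha}$ with a prescribed, for example strictly decreasing, energy. Their layers stay arbitrarily close to horizontal lines in $C^{1,\beta}$. Every trajectory is unique, and the flow map stays close to the identity in $C^{0,\gamma}$ for all time, where $\gamma<1$ is arbitrary. No passive scalar is anomalously dissipated. In the opposite direction, Theorem 2 shows that a flow map of class $C^1$ forces energy conservation for every $\alpha>0$. Thus a dissipative H\"older continuous flow can carry one $C^1$ material coordinate, but it cannot carry two.

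The construction also gives a new proof of the theorems of \cite{GR,DLY} on the existence of non-conservative planar flows, with no gluing and no Newton iteration. Almost all of the energy is carried by shear flows along the layers. Such flows can only balance a stress which has the layers as principal curves. The main idea is that a more general stress can be brought into this form by corrugating the layers slightly, at an oblique angle.

Several ingredients come from earlier work. Convex integration by volume-preserving deformations is due to Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}, whose paper is the closest to ours in its aims. They obtain steady three-dimensional flows, with a small H\"older exponent, which have a distinguished flow map of H\"older exponent close to $1$. For related work in magnetohydrodynamics see \cite{GS}. Fast oscillations in time are used in \cite{GR}, and travelling waves together with a scalar energy corrector in \cite{DLY}. The correction of amplitudes by finitely many Picard iterations goes back to K\"all\'en \cite{Ka}, and the use of shear flows of several generations to the laminates of \cite{ChS}.

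Our solutions are not steady and have no free surface. In particular, we do not decide the question asked in \cite{VZ} about steady waves with $\alpha\le 1/3$. What we show is that the existence of a $C^1$ height function does not by itself lower the exponent $1/3$.

\section{Classical formulations of the stratified flow problem}

\subsection{The velocity formulation}
Let $\Tt=\Rr/2\pi\mathbb Z$ and $x=(x_1,x_2)\in\Tt^2$. An integral with no domain indicated is an average over $\Tt^2$. We label each particle by its height at rest, $\rho$, and assume that $\rho-x_2$ is periodic. In the Boussinesq approximation the equations of motion are
\begin{subequations}\label{EB}
\begin{align}
\partial_tu+\dv(u\otimes u)+\nabla P&=g(\rho-x_2)e_2,\label{mom}\\
\dv u&=0,\label{inc}\\
\partial_t\rho+u\cdot\nabla\rho&=0,\label{tra}
\end{align}
\end{subequations}
where the constant $g\ge0$ is the square of the buoyancy frequency. For $g=0$ these are the Euler equations of a homogeneous fluid, and $\rho$ is a passive label. Smooth solutions conserve the energy
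\[
\cE(t)=\frac12\int |u|^2+g(\rho-x_2)^2 .
\]

\subsection{The height formulation}
Suppose that the flow does not overturn, in the sense that $\partial_2\rho>0$. Define $h$ by $\rho(t,x_1,h(t,x_1,p))=p$, and regard $u$ and $P$ as functions of $(t,x_1,p)$. Then \eqref{EB} becomes
\be\label{height}
\begin{gathered}
h_t+u_1h_{x_1}=u_2,\qquad (h_p)_t+(u_1h_p)_{x_1}=0,\\
(u_1h_p)_t+\big((u_1^2+P)h_p\big)_{x_1}-(Ph_{x_1})_p=0,\\
(u_2h_p)_t+(u_1u_2h_p)_{x_1}+P_p=g(p-h)h_p.
\end{gathered}
\ee

\section{Weak formulations of the stratified flow problem}

\subsection{Weak velocity formulation}
By a \emph{weak solution} we mean a pair $(u,\rho)$, with $u$ H\"older continuous and $\rho$ of class $C^1$, such that \eqref{mom}--\eqref{inc} hold in the sense of distributions for some $P$, and \eqref{tra} holds pointwise. The pressure can then be taken to be continuous. A \emph{trajectory} is any $C^1$ solution of $\dot X=u(t,X)$. When trajectories are unique, $X(t,s,x)$ denotes the position at time $t$ of the particle which is at $x$ at time $s$.

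\subsection{Weak height formulation}
If a weak solution satisfies $\partial_2\rho>0$, then the map $(t,x)\mapsto(t,x_1,\rho)$ is a $C^1$ diffeomorphism. Changing variables in the integrals against $C^1$ test functions, as in \cite{VZ}, shows that \eqref{height} holds in the sense of distributions. The solutions constructed below therefore satisfy both formulations.

\section{Dissipation without overturning or mixing}

The following facts are known for the Euler equations on $\Tt^2$, the first from \cite{CET} and the second from \cite{GR,DLY}.

\smallskip
{\it A continuous solution in $L^\infty_tC_x^{0,\alpha}$ with $\alpha>1/3$ conserves its energy. For every $\alpha<1/3$ there are solutions of class $C^{0,\alpha}$ with strictly decreasing energy.}
\smallskip

The proof in \cite{CET} gives the kinetic energy balance also in the presence of a continuous force. Hence the first statement holds for \eqref{EB} as well. We strengthen the second statement as follows.

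\begin{theorem}\label{main}
Let $\alpha\in(0,1/3)$ and $\gamma\in(0,1)$. There exists $\beta>0$ with the following property. Let $g\ge0$ and $\eta\in(0,1)$, and let $e:\Rr\to\Rr$ be bounded and Lipschitz, with $\inf e>0$. Then \eqref{EB} has a weak solution with $u\in C^{0,\alpha}(\Rr\times\Tt^2)$ and $\rho-x_2\in C^{1,\beta}(\Rr\times\Tt^2)$ such that:
\begin{itemize}
\item[(i)] $\cE(t)=e(t)$ for all $t\in\Rr$;
\item[(ii)] $\|\rho(t,\cdot)-x_2\|_{C^{1,\beta}(\Tt^2)}\le\eta$ for all $t\in\Rr$, so that the flow never overturns;
\item[(iii)] exactly one trajectory passes through each point, the maps $X(t,s,\cdot)$ are area-preserving homeomorphisms, and
\[
\|X(t,s,\cdot)-\id\|_{C^{0,\gamma}(\Tt^2)}\le\eta\qquad\text{for all }t,s\in\Rr.
\]
\end{itemize}
If two such functions $e$ agree for $t\le0$, then the corresponding solutions can be chosen to agree for $t\le0$.
\end{theorem}

\begin{corollary}\label{cor}
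Let $u$ be a velocity field constructed in Theorem \ref{main}, and let $\vartheta_0\in L^2(\Tt^2)$. Then $\vartheta_0\circ X(0,t,\cdot)$ is the only weak solution in $L^\infty_tL^2_x$ of $\partial_t\vartheta+u\cdot\nabla\vartheta=0$ with datum $\vartheta_0$. The solutions of $\partial_t\vartheta^\kappa+u\cdot\nabla\vartheta^\kappa=\kappa\Delta\vartheta^\kappa$ with the same datum satisfy
\[
\lim_{\kappa\to0}\kappa\int_0^T\!\!\int|\nabla\vartheta^\kappa|^2\,dt=0\qquad\text{for every }T>0.
\]
\end{corollary}

Theorem \ref{main} is false for $\alpha>1/3$. The next result, applied to $\xi(t,\cdot)=X(0,t,\cdot)$, shows that it is also false, for every $\alpha>0$, if the flow map is required to be $C^1$.

\begin{theorem}\label{rigid}
Let $I$ be a compact interval, and let $(u,\rho)$ be a weak solution with $u\in C^{0,\alpha}(I\times\Tt^2)$ for some $\alpha>0$. Suppose that $\xi-x\in C^1(I\times\Tt^2;\Rr^2)$, that $\det\nabla\xi\neq0$ everywhere, and that $\partial_t\xi+u\cdot\nabla\xi=0$. Then $\cE$ is constant.
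\end{theorem}

\subsection{Estimates in frames}
We shall estimate derivatives of all orders at once, which makes it unnecessary to regularize the velocity. The construction has stages $q=0,1,\dots$ and depends on a small number $\eps_0$. Throughout, constants are independent of $q$ and of $\eps_0$, and $\eps_0$ is chosen last.

A \emph{frame} on a manifold is a family $\cX=(X_i)$ of at most five smooth vector fields. For a smooth function $f$ let $|f|_j=\max\|X_{i_1}\cdots X_{i_j}f\|_\infty$, where the maximum is taken over all words of length $j$. We write
\be\label{O}
f=O(A)\text{ in }\cX\qquad\text{if}\qquad |f|_j\le C^{j+1}j!^2A\quad\text{for all }j\ge0.
\ee
\emph{The symbol $O$ always has this meaning}, componentwise for vectors and tensors. If $f=O(A)$ and $f'=O(A')$, then $X_if=O(A)$ and, by the Leibniz rule, $ff'=O(AA')$. The estimate \eqref{O} survives if the fields $X_i$ are multiplied by bounded constants.

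\begin{lemma}\label{frames}
\textup{(i)} Let $\Phi$ be a smooth map from a manifold with frame $\cX$ to a manifold with frame $\cY$, such that $X_i(f\circ\Phi)=\sum_lc_{il}\,(Y_lf)\circ\Phi$ for all $f$. Suppose either that $c=O(1)$ in $\cX$, or that $c=c'\circ\Phi$ with $c'=O(1)$ in $\cY$. If $f=O(A)$ in $\cY$, then $f\circ\Phi=O(A)$ in $\cX$.

\textup{(ii)} Let $\cX$ be a frame on the product of the time axis with a compact manifold, and suppose that the commutators $[X_i,X_l]$ are combinations of the fields of $\cX$ with coefficients $O(1)$. Let $L$ be such a combination with coefficients $O(\eps)$, where $\eps\le\eps_0$, and suppose that its flow $\Phi^s$ exists and preserves $t$. If $f=O(A)$, then, uniformly for $s\in[0,1]$,
\[
f\circ\Phi^s=O(A),\qquad f\circ\Phi^s-f=O(\eps A).
\]
\end{lemma}

\begin{proof}
(i) Suppose that $|f|_j\le AC^jj!^2$ for all $j$, that $|c|_i\le C_1R^ii!^2$ for $i<n$, and that $R\ge15CC_1$. We claim that, for every word $Y^w$ of length $j$ and every $l\le n$,
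\be\label{comp}
|(Y^wf)\circ\Phi|_l\le AC^jR^l(l+j)!^2.
\ee
This is clear for $l=0$. If it holds up to order $l<n$, then the Leibniz rule bounds the left-hand side at order $l+1$ by
\[
5AC_1C^{j+1}R^l\sum_{i=0}^l\binom li\, i!^2(l+j+1-i)!^2\le15AC_1C^{j+1}R^l(l+j+1)!^2,
\]
because $\sum_i\binom li^{-1}\le3$. This proves \eqref{comp}, and with it the first case. In the second case, the required bounds on $c$ follow by induction on $n$ from \eqref{comp} with $f=c'$ and $A=C_1$.

(ii) We have $[X_i,L]=\sum_l\Gamma_{il}X_l$ with $|\Gamma|_j\le \eps C^{j+1}j!^2$. Then $X_i(f\circ\Phi^s)=\sum_lc^s_{il}(X_lf)\circ\Phi^s$, where $\partial_sc^s=c^s(\Gamma\circ\Phi^s)$ and $c^0$ is the identity matrix. We work on an arbitrary compact time interval, so that $M_n=\sup_s|c^s|_n$ is finite. Let $R=30C$, and suppose that $M_i\le2R^ii!^2$ for $i<n$. By \eqref{comp}, $|\Gamma\circ\Phi^s|_i\le C\eps R^ii!^2$ for $i\le n$. Hence
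\[
M_n\le|c^0|_n+5C\eps(M_n+6R^nn!^2),
\]
and $M_n\le2R^nn!^2$ if $40C\eps\le1$. Thus $c^s=O(1)$, and (i) applies. The last assertion follows from $f\circ\Phi^s-f=\int_0^s(Lf)\circ\Phi^{s'}ds'$.
\end{proof}

Part (i) covers changes of frame. It also covers compositions with fixed functions of Gevrey class $2$, such as the cosine, or powers on a compact subset of $(0,\infty)$.

Let $U_0=O(1)$ be a tuple of functions. We call a map $\cT$ \emph{regular} if $\cT(U)=O(1)$ whenever $U=O(1)$ and $\|U-U_0\|_\infty\le1/10$, and if this remains true when $U$ depends on an additional variable $\varsigma\in[0,1]$ and the field $\kappa^{-1}\partial_\varsigma$ is added to the frame, uniformly in $\kappa>0$. The constant for $\cT(U)$, and the required smallness of $\eps_0$, may depend on the constant for $U$.

\begin{lemma}\label{picard}
If $\cT$ is regular and $\eps\le\eps_0$, then for each fixed $j$ there exists $U=U_0+O(\eps^{1/2})$ such that $U=U_0+\eps^{1/2}\cT(U)+O(\eps^j)$.
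\end{lemma}

\begin{proof}
Let $U_{i+1}=U_0+\eps^{1/2}\cT(U_i)$. If $U_i-U_{i-1}=O(\kappa)$, then $U^\varsigma=(1-\varsigma)U_{i-1}+\varsigma U_i$ is $O(1)$ in the enlarged frame. Hence $\partial_\varsigma\cT(U^\varsigma)=O(\kappa)$, and $U_{i+1}-U_i=O(\eps^{1/2}\kappa)$. We take $U=U_{2j}$.
\end{proof}

The maps $\cT$ used below are estimated only by the rules above and by integrations in variables other than $\varsigma$. Since $\partial_\varsigma$ commutes with these integrations and with our frames, the same estimates show that the maps are regular.

\subsection{Deformations and fast phases}
We write $a^\perp=(a_2,-a_1)$, $\nabla^\perp=(\partial_2,-\partial_1)$ and $a\odot c=a\otimes c+c\otimes a$. For symmetric tensors, $S(a,c)=a\cdot Sc$, and $S\equiv S'$ means that $S-S'$ is a scalar function times the identity. Every tensor $\nabla^\perp\otimes\nabla^\perp\varphi$ is symmetric and divergence-free.

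\begin{lemma}\label{deform}
Let $u$ and $Q$ be smooth periodic vector fields with $\dv u=0$. Set $D=\partial_t+u\cdot\nabla$, $\cD Q=DQ-Q\cdot\nabla u$ and $Z=\dv Q$. Let $\Phi^s$ be the flow of $L=\nabla^\perp Z\cdot\nabla$ at fixed $t$, let $\Phi=\Phi^1$, and put
\[
\Psi=-\int_0^1(DZ)\circ\Phi^s\,ds,\qquad G=\int_0^1(1-s)(DZ)\circ\Phi^s\,ds,\qquad w=\nabla^\perp\Psi.
\]
Let $\tilde u=u+w$ and $\tilde D=\partial_t+\tilde u\cdot\nabla$. Then $\tilde D(f\circ\Phi)=(Df)\circ\Phi$ for all $f$. Moreover, $\tilde D\tilde u-Du-\dv\cI$ is a gradient, where
\be\label{inertia}
\cI=w\otimes w-2\Psi H+\nabla(\cD R)^\perp+\big(\nabla(\cD R)^\perp\big)^T,\qquad R=-\cD Q-G\nabla^\perp Z+\nabla^\perp\psi.
\ee
Here $H$ is the symmetric matrix with rows $\nabla^\perp u_i$, and $\psi$ is any smooth periodic function.
\end{lemma}

\begin{proof}
Write $L_F=\nabla^\perp F\cdot\nabla$ and $e^{sL}f=f\circ\Phi^s$. Since $\dv u=0$, we have $[D,L_F]=L_{DF}$. Since $\Phi^s$ preserves area, $e^{sL}L_Fe^{-sL}=L_{F\circ\Phi^s}$. Therefore $\partial_s(e^{sL}De^{-sL})=-L_{(DZ)\circ\Phi^s}$, and integration in $s$ gives the first assertion.

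An integration by parts in $s$ gives $\Psi=-DZ-LG$. Since $D\dv=\dv\cD$, it follows that $\Psi=\dv R$ and $D\Psi=\dv\cD R$. The identity $[D,L_\Psi]=L_{D\Psi}$ reads $Dw=\nabla^\perp D\Psi+w\cdot\nabla u$, so that
\[
\tilde D\tilde u-Du=\nabla^\perp\dv\cD R+2w\cdot\nabla u+\dv(w\otimes w).
\]
Finally, $w\cdot\nabla u=-\dv(\Psi H)$, and $\dv(\nabla V^\perp+(\nabla V^\perp)^T)=\nabla^\perp\dv V+2\nabla\dv V^\perp$ for every vector field $V$.
\end{proof}

In particular, if $D\rho=0$ and $\tilde\rho=\rho\circ\Phi$, then $\tilde D\tilde\rho=0$ exactly. Also
\be\label{drho}
\tilde\rho-\rho=\int_0^1(L\rho)\circ\Phi^s\,ds,\qquad \Phi-\id=\int_0^1(\nabla^\perp Z)\circ\Phi^s\,ds,
\ee
and $\tilde\rho-\rho$ has zero average because $L\rho$ does.

A \emph{symbol} is a function $f(t,x,\theta)$ with $\theta\in\Tt$. Its mean in $\theta$ is denoted by $\av f$. If $\av f=0$, then $\partial_\theta^{-1}f$ is its primitive with zero mean. Given a phase $\Theta(t,x)\in\Tt$, we evaluate symbols at $\theta=\Theta$. The operators $\nabla$ and $D$ then correspond to
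\[
\nabla^\sharp=\nabla+(\nabla\Theta)\partial_\theta,\qquad D^\sharp=D+(D\Theta)\partial_\theta.
\]
These fields are tangent to the hypersurfaces $\theta-\Theta=\text{constant}$, each of which is a copy of $\Rr\times\Tt^2$. Applying Lemma \ref{deform} on every such hypersurface, we see that the lemma and \eqref{drho} hold for symbols, with $\nabla^\sharp,D^\sharp$ in place of $\nabla,D$. Our frames will be invariant under translations in $\theta$, so that $\av\cdot$ and $\partial_\theta^{-1}$ preserve \eqref{O}. The spatial average $\int f$ of a symbol is always taken after evaluation. It satisfies $\frac d{dt}\int f=\int D^\sharp f$.

\subsection{The iteration}
Fix an integer $N\ge4$ and a number $K\ge1$. Constants may depend on both. Let
\[
\eps_{q+1}=\eps_q^{1+1/N},\qquad\delta_q=\eps_q^{N^2},\qquad\omega_q=\eps_q^{-2N^2-9N},\qquad\ell_q=(\eps_q\omega_q)^{-1}.
\]
In this subsection we assume that
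\be\label{norm}
0\le g\le1,\qquad \delta_0^2\le e\le K\delta_0^2,\qquad \operatorname{Lip}e\le1.
\ee
Let $J_q$ denote space-time mollification at scale $\ell_q$, with a fixed nonnegative kernel of Gevrey class $2$ which has compact support in $\{t>0\}$.

A \emph{state of level $q$} consists of smooth functions $u,\rho,\sigma,r$ of $(t,x)$ and $d$ of $t$, with the following properties. We write $D=\partial_t+u\cdot\nabla$, $n=\nabla\rho$, $b=n^\perp$, and
\[
B_q=J_q(\rho-x_2),\qquad E_q=J_q\Big(2e-g\int(\rho-x_2)^2\Big).
\]
First, $\dv u=0$, $D\rho=0$, and $\rho-x_2$ is periodic with zero average. Secondly, for some periodic $P$,
\begin{gather}
Du+\dv S+\nabla P=gB_qe_2,\qquad S=\delta_q^2\big(\sigma\,b\otimes b+\eps_q^2r\,b\odot n\big),\label{sub}\\
\int|u|^2+\delta_q^2\sigma|n|^2=E_q+\delta_q^2\eps_q^3d.\label{en}
\end{gather}
Thirdly, $\sigma\ge1$, $1/2\le r\le2$ and, in the frame $\cX_q=(D/\omega_q,\ \delta_q\nabla/\omega_q)$,
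\be\label{ind}
|f|_j\le3Kj!^2\qquad\text{for all }j\ge0\text{ and all }f\in\{u,\ \nabla u/\omega_q,\ n,\ \sigma,\ r,\ d\}.
\ee

At a fixed level $q$ we omit the index, and we mark level $q+1$ by a prime. Thus $\delta'=\eps^N\delta$ and $\omega'=\eps^{-2N-9}\omega$. We use the frequencies and the tolerance
\[
\mu=\Big\lceil\frac{\omega}{\eps^2\delta}\Big\rceil,\qquad\nu=\frac\omega{\eps^3},\qquad\Lambda=\Big\lceil\frac{\eps\omega'}\delta\Big\rceil,\qquad\tau=\delta'^2\eps^5 .
\]
They satisfy
\be\label{par}
\frac{\delta\mu}\nu\le2\eps,\qquad\frac\mu\Lambda\simeq\eps^{2N+6},\qquad\Lambda\simeq\eps^{-3N^2-11N-8},\qquad\frac{\delta\nu}\Lambda+\frac{\delta^2\mu}\Lambda+\ell\le3\tau.
\ee

\begin{proposition}\label{prop}
There is an absolute constant $c_0\in(0,1/10)$ such that the following holds if $\eps_0$ is small. For every state of level $q$ with $|u|\le1$ and $|n-e_2|\le c_0$, there is a state of level $q+1$ such that
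\be\label{incr}
u'-u=O(\delta),\qquad n'-n=O(\eps)\qquad\text{in }\cY=\Big(\frac{D'}{\delta\Lambda},\frac\nabla\Lambda\Big).
\ee
Moreover, $\rho'=\rho\circ\Phi_1\circ\Phi_2$, where $\Phi_1,\Phi_2$ are deformations as in Lemma \ref{deform} which together take $u$ to $u'$, and
\be\label{disp}
\|\Phi_i-\id\|_\infty\le C/\mu\le C\eps^{3N^2},\qquad\|\nabla\Phi_i\|_\infty\le C\eps^{-2N-6}.
\ee
\end{proposition}

\begin{proof}
Steps 1--3 remove most of the term $b\odot n$ from $S$ by corrugating the layers. Step 4 removes most of the term $b\otimes b$ by a shear flow along the new layers.

\medskip\noindent\emph{Step 1: an almost transported wave.}
Let $k=(1,1)$ and $\Theta=\mu k\cdot x$. In Steps 1--3 we use the frame
\[
\Big(\frac{\eps D^\sharp}\omega,\ \frac\nabla{\eps\mu},\ \partial_\theta\Big).
\]
Estimates in $\cX_q$ remain valid in this frame. It satisfies the commutator hypothesis of Lemma \ref{frames}(ii), because $[\partial_i,D^\sharp]=\partial_iu\cdot\nabla+\mu (k\cdot\partial_iu)\partial_\theta$. If $f=O(1)$, then $\int f=O(1)$. If in addition $\av f=0$, then $\int f=-(2\mu)^{-1}\int k\cdot\nabla\partial_\theta^{-1}f$, which gains a factor $\eps$. Using this twice, we get
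\be\label{mean}
\int f=\int\av f+O(\eps^2)\qquad\text{whenever }f=O(1).
\ee

Fix $M=M(N)$ such that $\mu\eps^M\le1$. For $i\in\mathbb Z$ let $t_i=i\eps/\omega$ and, for $|t-t_i|\le\eps/\omega$, let
\[
s_i=\sum_{j=1}^M\frac{(t_i-t)^j}{j!}D^{j-1}u,\qquad\theta_i=\theta+\mu k\cdot s_i.
\]
The sum for $Ds_i$ telescopes, and gives $D^\sharp\theta_i=\mu (t_i-t)^Mk\cdot D^Mu/M!=O(1)$. From $\partial_lDf=D\partial_lf+\partial_lu\cdot\nabla f$ we obtain $\nabla D^{j-1}u=O(\omega^j)$ in $\cX_q$, so that $\nabla\theta_i=O(\eps\mu)$. Thus all first derivatives of $\theta_i$ along the frame are $O(1)$.

Choose $\chi$ of Gevrey class $2$, supported in $(-1,1)$, with $\sum_i\chi(\cdot-i)^2=1$. Let $p_i=1$ for even $i$ and $p_i=2$ for odd $i$, and set
\[
W=\sqrt2\sum_i\chi(\omega t/\eps-i)\,p_i^{-2}\cos(p_i\theta_i).
\]
By Lemma \ref{frames}(i), and since overlapping terms have different frequencies in $\theta$,
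\[
W=O(1),\qquad\av W=0,\qquad\av{(\partial_\theta^2W)^2}=1.
\]

\medskip\noindent\emph{Step 2: the corrugation.}
Let $k_b=k\cdot b$ and $k_n=k\cdot n$. Both are close to $1$, and
\[
k^\perp\cdot n=-k_b,\qquad k^\perp\cdot b=k_n,\qquad k_b^2+k_n^2=2|n|^2.
\]
We introduce three unknowns, all $O(1)$: a function $Y(t,x)\ge1/10$, a function $m(t)$, and a symbol $f$ with $\av f=0$. Put
\[
z_0=\Big(\frac{k_nY}{\sigma k_b^5}\Big)^{1/2}W,\qquad A=-k_b\,\partial_\theta^2z_0,\qquad F=\frac{\sigma|n|^2}{k_n}A+\eps^{1/2}f.
\]
Then $\av A=\av F=0$ and $\sigma k_b^3\av{A^2}=k_nY$.

We apply Lemma \ref{deform} with $Q=\frac12\eps\mu^{-3}k\,\partial_\theta^{-1}z_0$ and $\psi=0$, and call the deformation $\Phi_1$. Then $Z=\eps\mu^{-2}(z_0+O(\eps))$. Since $k^\perp\cdot k=0$,
\[
L=\mu(\partial_\theta Z)k^\perp\cdot\nabla+\mu(\nabla^\perp Z\cdot k)\partial_\theta+\nabla^\perp Z\cdot\nabla .
\]
This field has coefficients $O(\eps^2)$ in the frame, so Lemma \ref{frames}(ii) applies. We find that $\Psi$ and $G$ are $O(\omega/\mu^2)$, that $w=O(\omega/\mu)$, and that $R=O(\omega/\mu^3)$. Since $\omega/\mu\le\eps^2\delta$ and $\int u\cdot w=-\int\Psi\,\nabla^\perp\cdot u$, it follows that
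\be\label{small}
\cI=O(\eps^3\delta^2),\qquad\int|\tilde u|^2=\int|u|^2+O(\eps^4\delta^2).
\ee
By \eqref{drho}, $\tilde\rho-\rho=\eps\mu^{-1}(-k_b\partial_\theta z_0+O(\eps))$. Write $\tilde n=n+\nabla^\sharp(\tilde\rho-\rho)=n+\eps n_*$ and $\tilde b=\tilde n^\perp$. Then
\be\label{nstar}
n_*=Ak+O(\eps),\qquad\av{n_*}=\eps^{-1}\nabla\av{\tilde\rho-\rho}=O(\eps^2).
\ee
Let
\[
T=\mu^{-2}\nabla^{\sharp\perp}\otimes\nabla^{\sharp\perp}\partial_\theta^{-2}F=F\,k^\perp\otimes k^\perp+O(\eps),
\]
and note that $\av T=0$. The field $\tilde u$ satisfies the momentum equation in \eqref{sub}, with the same force, a new pressure, and the stress
\[
\tilde S=S-\cI+\delta^2\big(\eps T+\eps^2m\,e_1\otimes e_1\big).
\]

\medskip\noindent\emph{Step 3: choice of the unknowns.}
Let $\gap S=((S_{11}-S_{22})^2+4S_{12}^2)^{1/2}$ be the difference of the eigenvalues of $S$. It can be computed in any orthonormal basis. We want the two quantities
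\[
\Gamma_1=\delta^{-2}\big(\tilde S(\tilde b,\tilde n)-\delta'^2\eps'^2|\tilde n|^4\big),\qquad
\Gamma_2=\delta^{-2}\Big(\int\big(|\tilde u|^2+\gap\tilde S\big)-E_q\Big)
\]
to be negligible. Expanding the first gives
\begin{align*}
\Gamma_1={}&\eps\big(\sigma|n|^2\,b\cdot n_*+T(b,n)\big)\\
&+\eps^2\big(\sigma(n\cdot n_*)(b\cdot n_*)+T(n_*^\perp,n)+T(b,n_*)+r|n|^4+mb_1n_1\big)+O(\eps^3).
\end{align*}
The first bracket equals $\sigma|n|^2k_bA-k_bk_nF+O(\eps)$, and by \eqref{nstar} its mean is $O(\eps^2)$. The first three terms in the second bracket add up to $\sigma k_bk_nA^2-2k_bAF+O(\eps)$. Up to $O(\eps^{1/2})$, the mean of this sum is
\[
\sigma\av{A^2}\,\frac{k_b}{k_n}\big(k_n^2-2|n|^2\big)=-\sigma\av{A^2}\frac{k_b^3}{k_n}=-Y.
\]
This is the term which cancels $r$. We have shown that
\begin{align}
\Gamma_1-\av{\Gamma_1}&=-\eps^{3/2}k_bk_n\big(f+O(\eps^{1/2})\big),\label{g1}\\
\av{\Gamma_1}&=\eps^2\big(-Y+r|n|^4+mb_1n_1+O(\eps^{1/2})\big).\label{g2}
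\end{align}

Let $c_1=2k_n/(k_b|n|^2)$ and $c_2=(b_1^2-n_1^2)/|n|^2$. Taylor's formula in the basis $b/|n|$, $n/|n|$ gives
\[
\delta^{-2}\gap\tilde S=\sigma|n|^2+\eps\frac{T(b,b)-T(n,n)}{|n|^2}+\eps^2\Big(c_2m+\frac{2T(b,n)^2}{\sigma|n|^6}\Big)+O(\eps^3).
\]
Here $T(b,n)=-\sigma|n|^2k_bA+O(\eps^{1/2})$. By \eqref{en}, \eqref{mean} and \eqref{small},
\be\label{g3}
\Gamma_2=\eps^2\Big(\int(c_1Y+c_2m)+O(\eps^{1/2})\Big).
\ee

Consider the linear system $Y-mb_1n_1=F_1(t,x)$, $\int(c_1Y+c_2m)=F_2(t)$. Its solution is
\[
m=\frac{F_2-\int c_1F_1}{\int(c_2+c_1b_1n_1)},\qquad Y=F_1+mb_1n_1.
\]
For $n=e_2$ we have $c_1=2$, $c_2=1$ and $b_1n_1=0$. We fix $c_0$ so small that the denominator is at least $1/2$, and that the solution $(Y_0,m_0)$ for $F_1=r|n|^4$, $F_2=0$ satisfies $Y_0\ge1/4$. This choice is absolute, because $1/2\le r\le2$.

By \eqref{g1}--\eqref{g3}, the equations $\Gamma_1=\Gamma_2=0$ now take the form
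\[
(Y,m,f)=(Y_0,m_0,0)+\eps^{1/2}\cT(Y,m,f).
\]
The map $\cT$ is regular. Its components are, respectively, independent of $\theta$, a function of $t$ alone, and of zero mean in $\theta$. By Lemma \ref{picard} we can choose the unknowns so that $\Gamma_1$ and $\Gamma_2$ are $O(\eps^{2N+5})=O(\tau/\delta^2)$. Decomposing $\tilde S$ along $\tilde b$ and $\tilde n$, and using $\delta'^4/\delta^2\le\tau$ in the formula for the gap, we obtain
\be\label{after}
\begin{gathered}
\tilde S\equiv\delta^2\tilde\sigma\,\tilde b\otimes\tilde b+\delta'^2\eps'^2\,\tilde b\odot\tilde n+O(\tau),\qquad\tilde\sigma=\sigma+O(\eps),\\
\int|\tilde u|^2+\delta^2\tilde\sigma|\tilde n|^2=E_q+O(\tau).
\end{gathered}
\ee
We now evaluate at $\theta=\Theta$. Since $w=O(\omega/\mu)$, Lemma \ref{frames}(i) shows that all these estimates hold in the frame $(\eps\tilde D/\omega,\nabla/\mu)$. In particular $\tilde u-u=O(\eps^2\delta)$, $\nabla\tilde u=O(\omega)$ and $\tilde n-n=O(\eps)$ in that frame.

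\medskip\noindent\emph{Step 4: the shear flow.}
In Steps 4 and 5 we drop the tildes. We take the new phase $\Theta=\Lambda\rho-\nu t$, which is well defined in $\Tt$ because $\Lambda$ is an integer. Since $D\rho=0$,
\[
\nabla^\sharp=\nabla+\Lambda n\,\partial_\theta,\qquad D^\sharp=D-\nu\partial_\theta.
\]
We use the frame $(\eps D/\omega,\nabla/\mu,\partial_\theta)$, which again satisfies the commutator hypothesis. In this frame $\nabla^\sharp$ costs a factor $\Lambda$, and $D^\sharp$ costs a factor $\nu$.

Let $a(t,x)=O(1)$. We apply Lemma \ref{deform} with
\[
Q=\frac{\delta a\cos\theta}{\nu\Lambda^2}\frac n{|n|^2},\qquad\text{so that}\qquad Z=\frac\delta{\nu\Lambda}\big(-a\sin\theta+O(\mu/\Lambda)\big),
\]
and call the deformation $\Phi_2$. We denote the new velocity and label by $u'$ and $\rho'$. Since $b\cdot n=0$,
\[
L=\Lambda(\partial_\theta Z)\,b\cdot\nabla+\Lambda(\nabla^\perp Z\cdot n)\partial_\theta+\nabla^\perp Z\cdot\nabla.
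\]
The coefficients of $L$ in the frame are $O(\delta\mu/\nu)=O(\eps)$. Moreover, $L\rho=\nabla^\perp Z\cdot n=O(\eps/\Lambda)$. Hence, by \eqref{drho},
\be\label{nn}
\rho'-\rho=O(\eps/\Lambda),\qquad n'-n=O(\eps),\qquad b\cdot n'=b\cdot\nabla(\rho'-\rho)=O(\eps\mu/\Lambda).
\ee
Next, $\Psi=-\delta\Lambda^{-1}(a\cos\theta+O(\eps))$ and $G=O(\delta/\Lambda)$. Therefore
\[
w=\delta Vb+O(\delta\mu/\Lambda),\qquad V=\Lambda\delta^{-1}\partial_\theta\Psi=a\sin\theta+O(\eps).
\]
Since $\av{V^2}=a^2/2+O(\eps)$ and $\sigma\ge1/2$, we can apply Lemma \ref{picard} to the unknown $a^2/2$. It gives a function $a$ such that
\be\label{amp}
\delta^2\av{V^2}=\delta^2\sigma-2\delta'^2+O(\tau).
\ee

We now estimate $\cI$. Let $\Xi=\Lambda G\,\partial_\theta Z=O(\eps\delta/(\mu\Lambda))$. Then $G\nabla^{\sharp\perp}Z=\Xi b+O(\delta/\Lambda^2)$. Also $\cD Q=O(\delta/\Lambda^2)$. The choice $\psi=\Lambda^{-1}\partial_\theta^{-1}(\Xi-\av\Xi)$ in \eqref{inertia} gives
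\[
R=-\av\Xi b+O(\delta/\Lambda^2).
\]
The first term is independent of $\theta$, so $\nabla^\sharp\cD$ costs at most a factor $\mu\nu$ on it. On the second term the cost is $\Lambda\nu$. Thus $\nabla^\sharp\cD R=O(\delta\nu/\Lambda)$. Since $\Psi H=O(\delta\omega/\Lambda)$, we conclude from \eqref{par} that
\[
\cI=\delta^2V^2\,b\otimes b+O(\tau).
\]
The oscillating part of this tensor is cancelled by the divergence-free tensor
\[
T'=\delta^2\Lambda^{-2}\nabla^{\sharp\perp}\otimes\nabla^{\sharp\perp}\partial_\theta^{-2}(V^2-\av{V^2})=\delta^2(V^2-\av{V^2})\,b\otimes b+O(\tau).
\]
By \eqref{after} and \eqref{amp}, $u'$ satisfies the momentum equation with force $gB_qe_2$ and stress
\be\label{newS}
S'=S-\cI+T'\equiv\delta'^2\big(2\,b\otimes b+\eps'^2\,b\odot n\big)+O(\tau).
\ee

We evaluate at $\theta=\Theta$. Since $w=O(\delta)$ and $\nu\le\delta\Lambda$, Lemma \ref{frames}(i) transfers all our estimates to the frame $\cY$. This proves \eqref{incr}, and shows that $\nabla u'=O(\delta\Lambda)$. Spatial averages preserve estimates in $\cY$, because $\frac d{dt}\int f=\int D'f$. The trace of $T'$ is a Laplacian, so it has zero average, and $\int u\cdot w=-\int\Psi\,\nabla^\perp\cdot u=O(\tau)$. Hence \eqref{after} and \eqref{amp} also give
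\be\label{newE}
\int|u'|^2+2\delta'^2|n|^2=E_q+O(\tau).
\ee
For both deformations, the symbol of $\Phi_i-\id$ is $O(\eps/\mu)$ by \eqref{drho}. Together with \eqref{par}, this gives \eqref{disp}.

\medskip\noindent\emph{Step 5: the new state.}
The functions $\rho-x_2$ at levels $q$ and $q+1$ are uniformly bounded and uniformly Lipschitz in $(t,x)$, by the transport equation. They differ by at most $C/\mu\le\ell$. Therefore $B_{q+1}-B_q$ and $E_{q+1}-E_q$ are $O(\ell)$ in the frame $(\ell'\partial_t,\ell'\nabla)$. Since $1/\ell'\le\delta\Lambda$ and $u'=O(1)$ in $\cY$, Lemma \ref{frames}(i) shows that they are $O(\tau)$ in $\cY$.

The function $B_{q+1}-B_q$ has zero average. Let $v=g\Delta^{-1}(B_{q+1}-B_q)e_2$, and add $\nabla v+(\nabla v)^T$ to $S'$. This tensor is $O(\tau)$, because $\nabla\Delta^{-1}$ is convolution with an integrable kernel and commutes with $\partial_t$ and $\nabla$. Up to a gradient, the force has now become $gB_{q+1}e_2$. The form \eqref{newS} of the stress is unchanged, and \eqref{newE} holds with $E_{q+1}$ in place of $E_q$.

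Define $\sigma'$ and $r'$ by
\[
\delta'^2\sigma'|n'|^4=S'(b',b')-S'(n',n'),\qquad\delta'^2\eps'^2r'|n'|^4=S'(b',n').
\]
Then \eqref{sub} holds at level $q+1$. By \eqref{nn} and \eqref{newS},
\[
\sigma'|n'|^2=2|n|^2+O(\eps^5),\qquad\sigma'=2+O(\eps),\qquad r'=1+O(\eps+\eps^5/\eps'^2)=1+O(\eps).
\]
Hence \eqref{en} holds at level $q+1$, with $d'=O(\eps^5/\eps'^3)=O(\eps)$. Also $\nabla u'/\omega'=O(\eps)$. This gives the required bounds for $j=0$. Finally, each field of $\cX_{q+1}$ is the corresponding field of $\cY$ multiplied by a constant not exceeding $2\eps$. A function which is $O(1)$ in $\cY$ therefore satisfies $|f|_j\le C(2C\eps)^jj!^2\le j!^2$ in $\cX_{q+1}$ for all $j\ge1$. This proves \eqref{ind} at level $q+1$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $N\ge4$, and then $\beta\in(0,\alpha)$, such that
\be\label{choice}
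\alpha<\frac{N^2}{3N^2+11N+8},\qquad 3N^2(1-\sqrt\gamma)>2N+6,\qquad\beta<\frac1{3N^2+11N+8}.
\ee
Suppose that $0<e_-\le e\le Ke_-$. If $(u,\rho)$ is a solution with parameter $g$ and energy $e(t)$, then $(\kappa u(\kappa t,x),\rho(\kappa t,x))$ is a solution with parameter $\kappa^2g$ and energy $\kappa^2e(\kappa t)$. This scaling does not affect (ii) and (iii). Taking $\kappa=\delta_0/\sqrt{e_-}$ with $\eps_0$ small, we may therefore assume \eqref{norm}.

A state of level $0$ is given by $u_0=0$, $\rho_0=x_2$, $\sigma=E_0/\delta_0^2$, $r=1$ and $d=0$. Indeed, $S$ is independent of $x$, $2\le\sigma\le2K$, and each derivative of $\sigma$ in $\cX_0$ gains a factor $\eps_0$. For small $\eps_0$, the sums of the increments \eqref{incr} are so small that the conditions $|u|\le1$ and $|n-e_2|\le c_0$ persist. Hence Proposition \ref{prop} yields states $(u_q,\rho_q)$ of all levels.

By \eqref{incr} and the identity $\partial_t=D'-u'\cdot\nabla$, interpolation gives, in space-time,
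\[
\|u_{q+1}-u_q\|_{C^{0,\alpha}}\le C\delta_q\Lambda_q^\alpha,\qquad\|\nabla\rho_{q+1}-\nabla\rho_q\|_{C^{0,\beta}}\le C\eps_q\Lambda_q^\beta.
\]
By \eqref{par} and \eqref{choice}, the right-hand sides are bounded by a positive power of $\eps_q$. Recall that $\rho_q-x_2$ has zero average and that $\partial_t\rho_q=-u_q\cdot\nabla\rho_q$. It follows that $u_q\to u$ in $C^{0,\alpha}$ and $\rho_q-x_2\to\rho-x_2$ in $C^{1,\beta}$, and that (ii) holds if $\eps_0$ is small. The stresses tend to zero uniformly, and $B_q\to\rho-x_2$. Passing to the limit in \eqref{sub} against divergence-free test fields shows that $(u,\rho)$ is a weak solution. Passing to the limit in \eqref{en} gives (i).

We turn to (iii). Let $\xi_0=\id$ and $\xi_{q+1}=\xi_q\circ\Phi_1\circ\Phi_2$, with the deformations of level $q$. The maps $\xi_q(t,\cdot)$ are area-preserving diffeomorphisms of the form $\xi_q=(\zeta_q,\rho_q)$, and $(\partial_t+u_q\cdot\nabla)\xi_q=0$ by Lemma \ref{deform}. For any area-preserving map $(\zeta,\rho)$ we have $b\cdot\nabla\zeta=1$, so that $\nabla\zeta=b/|b|^2+cn$ for some function $c$. Under a deformation $\Phi$,
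\[
\nabla(\zeta\circ\Phi)=(\nabla\Phi)^T\big((b/|b|^2)\circ\Phi\big)+(c\circ\Phi)\nabla(\rho\circ\Phi).
\]
Since $|n|$ stays between $1/2$ and $2$, the norm $\|c\|_\infty$ increases by at most $C\|\nabla\Phi\|_\infty$. Thus the distortions add instead of multiplying, and \eqref{disp} gives
\[
\|\nabla\xi_{q+1}\|_\infty+\|\nabla\xi_{q+1}^{-1}\|_\infty\le C\sum_{j\le q}\eps_j^{-2N-6}\le C\eps_q^{-2N-6}.
\]
Using \eqref{disp} again and interpolating, we find that, uniformly in $t$,
\[
\|\xi_{q+1}-\xi_q\|_{C^{0,\sqrt\gamma}}+\|\xi_{q+1}^{-1}-\xi_q^{-1}\|_{C^{0,\sqrt\gamma}}\le C\eps_q^{3N^2(1-\sqrt\gamma)-2N-6}.
\]
By \eqref{choice}, $\xi_q$ converges to a family of area-preserving homeomorphisms $\xi(t,\cdot)$. For small $\eps_0$, both $\xi-\id$ and $\xi^{-1}-\id$ are as small as we wish in $C^{0,\sqrt\gamma}(\Tt^2)$, uniformly in $t$. Moreover, since $N^2>2N+6$,
\be\label{label}
\|(\partial_t+u\cdot\nabla)\xi_q\|_\infty=\|(u-u_q)\cdot\nabla\xi_q\|_\infty\le C\delta_q\eps_q^{-2N-6}\to0.
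\ee
Hence $\xi$ is constant along every trajectory of $u$. Trajectories exist by Peano's theorem. They are therefore unique, and $X(t,s,\cdot)=\xi(t,\cdot)^{-1}\circ\xi(s,\cdot)$. This gives (iii).

For two functions $e$ we may use the same $e_-$, $K$ and $\eps_0$. The operators $J_q$ involve only earlier times, and every other operation in the construction is local in time. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\vartheta$ be a weak solution, taken weakly continuous in time, and let $\varphi\in C^\infty(\Tt^2)$. Testing the equation with $\varphi\circ\xi_q$ and using \eqref{label}, we see that $\int\vartheta\,(\varphi\circ\xi)$ is independent of $t$. Hence $\vartheta=\vartheta_0\circ X(0,t,\cdot)$, and its $L^2$ norm is constant.

Along subsequences, $\vartheta^\kappa(t)$ converges weakly in $L^2$ for every $t$, and the limit is a weak solution. Thus such a solution exists, and $\liminf\|\vartheta^\kappa(T)\|_{L^2}\ge\|\vartheta_0\|_{L^2}$. The energy identity for $\vartheta^\kappa$ completes the proof.
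\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By \cite{CET}, it suffices to show that $u\in L_t^\infty C_x^{0,2/5}$. We may assume that $\alpha\le2/5$. For $\kappa\in(0,1)$ let $\varpi(r)=r^{2/5}+\kappa r^\alpha$. Let $A$ be the least number, not smaller than $1$, such that $|u(t,x)-u(t,y)|\le A\varpi(|x-y|)$ for all $t,x,y$. We shall bound $A$ independently of $\kappa$.

We first estimate the velocity along a trajectory, following an idea of \cite{I2}. Let the subscript $\ell\le1$ denote spatial mollification at scale $\ell$, and let $\mathbb P$ be the Leray projection. Fix $(t,x)$ and put $v=u(t,x)$. By \eqref{mom}, at the point $(t,x)$,
\[
(\partial_t+u\cdot\nabla)u_\ell=-\mathbb P\dv\big((u-v)\otimes(u-v)\big)_\ell+g\,\mathbb P\big((\rho-x_2)e_2\big)_\ell .
\]
The last term is bounded, because $\rho$ is Lipschitz. The mollified operator $\mathbb P\dv$ has a kernel on $\Rr^2$ which is bounded by $C(\ell+|z|)^{-3}$. Since $\varpi(|z|)\le\varpi(\ell)(1+|z|/\ell)^{2/5}$, the right-hand side is at most $CA^2\varpi(\ell)^2/\ell$. Consequently, along any trajectory,
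\be\label{along}
|\dot X(t)-\dot X(t_0)|\le CA\varpi(\ell)\qquad\text{for }|t-t_0|\le T:=\frac\ell{A\varpi(\ell)}.
\ee
Note that $T\le\ell^{3/5}$.

Let $\eta\in(0,1)$. Consider trajectories $X,X'$ at distance $r\le1$ at time $t_0$, let $z=X-X'$, and take $\ell=\eta r$. The difference $\xi(t,X)-\xi(t,X')$ is constant in time. It equals $M(t)z(t)$, where $M(t)$ is the mean of $\nabla\xi(t,\cdot)$ over the segment between the two particles. The matrix $\nabla\xi$ is uniformly continuous and uniformly invertible, and $u$ is bounded. Hence there is $r_0=r_0(\eta)>0$, independent of $\kappa$, such that
\[
|z(t)-z(t_0)|\le\eta r\qquad\text{if }r\le r_0\text{ and }|t-t_0|\le T.
\]
For small $r_0$, one of the times $t_0\pm T$ lies in $I$. Combining the last estimate with \eqref{along}, we obtain
\[
|\dot z(t_0)|\le\frac{\eta r}T+CA\varpi(\ell)\le CA\varpi(\eta r)\le C\eta^\alpha A\varpi(r).
\]
We fix $\eta$ so that $C\eta^\alpha\le1/2$. Since $\dot z(t_0)$ is an arbitrary increment of $u$ over a distance $r\le r_0$, we conclude that
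\[
A\le\max\big\{1,\ A/2,\ 2\|u\|_\infty r_0^{-2/5}\big\}.
\]
Thus $A$ is bounded independently of $\kappa$, and we let $\kappa\to0$.
\end{proof}

\end{document}
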